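# Bott vanishing for moduli spaces of stable rational curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Totaro proved Bott vanishing for the quintic del Pezzo surface $\overline M_{0,5}$. We extend his theorem to higher dimensions. Let $\kappa$ be the log canonical bundle of $\overline M_{0,n}$. For every $n$ and every nef line bundle $N$, we show that $\Omega^i\otimes\kappa\otimes N$ has no higher cohomology, in characteristic $0$ or $p\ge n-3$. It follows that $\overline M_{0,6}$, $\overline M_{0,7}$ and $\overline M_{0,8}$ satisfy Bott vanishing in these characteristics. In characteristic $0$, the F-conjecture implies Bott vanishing for all $n$. We also show that the F-conjecture is false in every positive characteristic.

## 1. Introduction

A smooth projective variety $X$ satisfies *Bott vanishing* if $H^j(X,\Omega^i_X\otimes L)=0$ for all ample $L$, all $i\ge0$ and all $j>0$.

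### Previous results

Bott proved this vanishing for projective space, and Danilov and Steenbrink extended it to toric varieties. Totaro [T1, Theorem 2.1] found the first non-toric rationally connected example: the quintic del Pezzo surface $\overline M_{0,5}$, over any field. The strongest later results in this direction that I know are these.

* Torres [Tor] proved Bott vanishing in characteristic $0$ for the GIT quotients $(\mathbf P^1)^n/\!/PGL_2$ with no strictly semistable points.
* Totaro [T2] showed that exactly 37 smooth complex Fano threefolds satisfy it.
* Kawakami and Totaro [KaT] proved it for varieties with an int-amplified endomorphism of degree invertible in the field.

For K3 and elliptic surfaces, which we do not treat, see [T1, W]. Other vanishing theorems that apply to $\overline M_{0,n}$ include Hacking's for the tangent bundle [Hac] and those for certain bundles on wonderful varieties [EFL, Li]. To my knowledge, Bott vanishing was not known for $\overline M_{0,n}$ for any $n\ge6$.

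### New results

Let $D$ be the boundary of $X=\overline M_{0,n}$, and put $\kappa=K_X+D$. We use additive and multiplicative notation for line bundles interchangeably.

**Theorem A.** *Let $n\geq4$, and let $k$ be a field of characteristic $0$ or of characteristic $p\ge n-3$. For every nef line bundle $N$ on $X=\overline M_{0,n}$ over $k$,*
$$H^j(X,\Omega^i_X\otimes\kappa\otimes N)=0\qquad(i\ge0,\ j>0).$$
*The same holds with $\Omega^i_X(\log D')$ in place of $\Omega^i_X$, for any union $D'$ of components of $D$.*

The one-dimensional boundary strata of $X$ are called *F-curves*. A divisor is *F-nef* if it has nonnegative degree on all of them. The *F-conjecture* [GKM] asserts that F-nef divisors are nef. The bundle $\kappa$ has degree exactly $1$ on every F-curve, so $L-\kappa$ is F-nef for every ample $L$. This leads to our extension of Totaro's theorem.

**Theorem B.** *Let $k$ be as in Theorem A.*

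1. *For $n\le8$, the variety $\overline M_{0,n}$ satisfies Bott vanishing.*
2. *For $n\le44$, the vanishing holds for every ample line bundle whose class is $S_n$-invariant.*
3. *For any $n$, the F-conjecture for $\overline M_{0,n}$ over $k$ implies Bott vanishing for it.*

For $n=5$ there is no restriction on the field, and we recover Totaro's theorem. The case $n=8$ and part (2) use the computer-assisted results of Fedorchuk and Mellit [FM]. Theorem A and the cases $n\le7$ do not.

The varieties $\overline M_{0,6},\overline M_{0,7},\overline M_{0,8}$ are not Fano. They have dimensions $3,4,5$ and Picard numbers $16,42,99$, whereas Torres's quotients have Picard number at most $\dim+3$. Over $\mathbf C$ the last two are not Mori dream spaces [Br, Mu]. They appear to be the first rationally connected varieties with Bott vanishing that are not Mori dream spaces.

Our last result describes how far the passage from Theorem A to Theorem B can go.

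**Theorem C.** *Let $k$ be algebraically closed.*

1. *The F-conjecture holds for all $\overline M_{0,m}$ with $m\le n$ if and only if $L-\kappa$ is nef for every ample line bundle $L$ on each of these spaces.*
2. *If $k$ has characteristic $p>0$ and $q\ge10^7$ is a power of $p$, then the F-conjecture is false for $\overline M_{0,q^6+1}$.*

Pixton [P] had disproved a stronger form of the F-conjecture, but his divisor is nef.

I do not decide whether Bott vanishing holds for all ample line bundles when $n\ge9$, nor whether the F-conjecture holds in characteristic $0$.

### Method

The forgetful maps filter $\Omega^1_X(\log D)$ by nef line bundles. Closely related structures are used by Keel and Tevelev [KT] and by Hacking [Hac]. We show that the induced filtration on the ordinary forms $\Omega^i_X$ has quotients $P\otimes\mathcal I_W$, where $P$ is nef and $W$ is a reduced union of strata.

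The key point is that $W$ is cut out, as a set, by sections of $P^{\otimes3}$. An arbitrarily small part of the positivity of $P$ therefore pays for the ideal sheaf, and Kawamata–Viehweg vanishing applies.

## 2. Standard facts

By flat base change we assume that $k$ is algebraically closed.

An *snc pair* $(Z,E)$ is a smooth projective variety with a reduced simple normal crossing divisor. A *stratum* is a connected component of an intersection of components of $E$. We count $Z$ itself as a stratum. Unions of strata always have the reduced structure.

Write $X_m=\overline M_{0,m}$, with boundary $\Delta_m$, so that $X=X_n$ and $D=\Delta_n$. We use the following facts from [Kn] and [KM].

**(M1)** The pair $(X_m,\Delta_m)$ is snc and comes from a relative snc pair over $\mathbf Z$. Each stratum is a product of spaces $X_{m'}$ with $m'\le m$, and every line bundle on it is an external product. By adjunction, $\kappa$ restricts to the external product of the bundles $\kappa$ of the factors. In particular it has degree $1$ on each F-curve.

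**(M2)** The components $D_S$ of $D$ correspond to unordered partitions $S\sqcup S^c$ of the markings with $|S|,|S^c|\ge2$. We have
$$\kappa\equiv\sum\Big(\frac{|S|\,|S^c|}{n-1}-1\Big)D_S .$$
Every coefficient is at least $(n-3)/(n-1)>0$.

**(M3)** The map $\pi_m:X_m\to X_{m-1}$ forgetting the last point is the universal curve. It has disjoint sections $s_1,\dots,s_{m-1}$, and $\Delta_m=\pi_m^{*}\Delta_{m-1}+\sum s_a$. At a node of a fiber it has the formal local form $z'z''=z$, where $z$ is an equation of a component of $\Delta_{m-1}$. Putting $\psi_m=\omega_{\pi_m}(\sum s_a)$, there is an exact sequence of vector bundles
$$0\to\pi_m^*\Omega^1_{X_{m-1}}(\log\Delta_{m-1})\to\Omega^1_{X_m}(\log\Delta_m)\to\psi_m\to0 .$$

We need one vanishing theorem.

**Theorem 2.1** (Kawamata–Viehweg; Deligne–Illusie, Hara). *Let $(Z,E)$ be an snc pair. Assume that $\operatorname{char}k=0$, or that $\operatorname{char}k=p\ge\dim Z$ and $(Z,E)$ lifts to $W_2(k)$. If $H$ is an ample $\mathbf Q$-divisor whose fractional part is supported on $E$, then $H^j(Z,K_Z+\lceil H\rceil)=0$ for $j>0$.*

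In characteristic $0$ this is Kawamata–Viehweg vanishing, and for $p>\dim Z$ it is [Har, Corollary 3.8]. We recall Hara's argument to show that it also covers $p=\dim Z$.

By [DI, §4.2], the complex $\tau_{<p}F_*\Omega^\bullet_Z(\log E)$ is the direct sum of its shifted cohomology sheaves. By [Har, Lemma 3.3], the inclusion $\Omega^\bullet_Z(\log E)\subset\Omega^\bullet_Z(\log E)(R)$ is a quasi-isomorphism for $0\le R\le(p-1)E$. Take $R=p\lceil H\rceil-\lceil pH\rceil$, apply $F_*$, and twist by $-\lceil H\rceil$. The numbers
$$b_l(H)=\sum_{i+j=l}h^j\big(Z,\Omega^i_Z(\log E)(-\lceil H\rceil)\big)$$
then satisfy $b_l(H)\le b_l(pH)$ for $l<p$. For $l<\dim Z$, Serre vanishing and duality give $b_l(p^eH)=0$ for $e\gg0$. Hence $H^l(Z,-\lceil H\rceil)=0$ for $l<\dim Z$, which is dual to the assertion.

## 3. A filtration of $\Omega^i_X$

For $4\le m\le n$, let $\rho_m:X\to X_m$ forget the last $n-m$ points. Call a point of a stable curve *special* if it is a node or a marked point. Let $\Sigma_m\subset X_m$ be the closed set of special points of the fibers of $\pi_m$. Define
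$$P_m=\rho_m^*\psi_m,\qquad W_m=\rho_m^{-1}(\Sigma_m).$$
For $I\subset\{4,\dots,n\}$, put
$$P_I=\bigotimes_{m\in I}P_m,\qquad W_I=\bigcup_{m\in I}W_m,$$
where $W_I$ has the reduced structure.

**Lemma 3.1.** *The bundle $P_I$ is globally generated. There are finitely many sections of $P_I^{\otimes3}$, each with divisor supported on $D$, whose common zero set is $W_I$. In particular $W_I$ is a union of strata.*

*Proof.* By pulling back and taking products of sections, it suffices to treat $\psi_m$ and $\Sigma_m$ on $X_m$.

For distinct $a,b<m$, there is a unique section $\eta_{ab}$ of $\omega_{\pi_m}(s_a+s_b)$ with residue $1$ along $s_a$. In a fiber, consider the chain of components joining $s_a$ to $s_b$. On each component of the chain, $\eta_{ab}=dx/x$ in a coordinate for which the chain enters at $0$ and leaves at $\infty$. On all other components it is zero.

As a section of $\psi_m$, the form $\eta_{ab}$ is therefore nonzero exactly at the following points of the fiber:

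* the non-special points of the components in the chain;
* the nodes joining consecutive components of the chain;
* the points $s_a$ and $s_b$.

So the $\eta_{ab}$ generate $\psi_m$, and their divisors are supported on $\Delta_m$.

For distinct $a,b,c<m$, consider the section $\eta_{ab}\eta_{bc}\eta_{ca}$ of $\psi_m^{\otimes3}$. The three chains have exactly one component in common. No node is traversed by all three, and no marked point is an end of all three. Thus the product is nonzero exactly at the non-special points of the common component. By stability, every component is the common component for some triple. The common zero set of these products is therefore $\Sigma_m$. ∎

By (M3), the bundles $\mathcal E_m=\rho_m^*\Omega^1_{X_m}(\log\Delta_m)$ form a flag of subbundles
$$0=\mathcal E_3\subset\mathcal E_4\subset\dots\subset\mathcal E_n=\Omega^1_X(\log D),\qquad \mathcal E_m/\mathcal E_{m-1}=P_m .$$
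In particular $\kappa=\sum P_m$ is globally generated. It is positive on every curve, because each $\psi_m$ is $\pi_m$-ample. So $\kappa$ is ample, as is well known.

**Proposition 3.2.** *In any characteristic, $\Omega^i_X$ has a filtration by coherent subsheaves whose successive quotients are*
$$P_I\otimes\mathcal I_{W_I},\qquad I\subset\{4,\dots,n\},\quad |I|=i .$$

*Proof.* Call a local basis $e_4,\dots,e_n$ of $\mathcal E_n$ *adapted* if $e_4,\dots,e_m$ is a basis of $\mathcal E_m$ for each $m$. Write $e_I=\bigwedge_{m\in I}e_m$, and order the $i$-element subsets $I$ by the value of $\sum_{m\in I}2^m$.

Let $F_I\subset\Omega^i_X(\log D)$ be spanned by the $e_J$ with $J\le I$. A change of adapted basis is triangular, so $F_I$ is a globally defined subbundle. Its quotient by the preceding one is $P_I$.

Intersect this filtration with $\Omega^i_X$. The successive quotients are $P_I\otimes\mathcal J_I$ for certain ideal sheaves $\mathcal J_I$. We show that $\mathcal J_I$ is radical and has zero set $W_I$.

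*Step 1: coordinates.* Fix a closed point $x\in X$, and put $\Gamma=\{m:x\notin W_m\}$. We claim that there are formal coordinates $z_1,\dots,z_r$ and $(u_m)_{m\in \Gamma}$ at $x$, and an adapted basis, such that:

1. $D$ is given by $z_1\cdots z_r=0$;
2. $e_m=du_m$ for $m\in \Gamma$;
3. the $e_m$ with $m\notin \Gamma$ form a basis of the $k$-vector space spanned by the $dz_a/z_a$.

We argue by induction on $n$, starting from the point $X_3$. Take such data at $\pi_n(x)$. By (M3) there are three cases.

* If $x$ is a non-special point of its fiber, add a fiber coordinate $u_n$ and put $e_n=du_n$.
* If $x$ is a marked point, add an equation $z$ of the section and put $e_n=dz/z$.
* If $x$ is a node, then $z_a=z'z''$ for some $a$, after absorbing a unit into $z'$. Replace $z_a$ by $z',z''$ and put $e_n=dz'/z'$. Property (3) persists because $dz_a/z_a=dz'/z'+dz''/z''$.

*Step 2: the ideals.* Let $\mathsf V$ be the $k$-span of $e_4,\dots,e_n$. For $\alpha\in\mathbf N^r$, let $\mathsf V_\alpha\subset \mathsf V$ be spanned by all the $du_m$ and by those $dz_a/z_a$ with $\alpha_a>0$.

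An element of the completion of $\Omega^i_X(\log D)$ at $x$ is uniquely a series
$$\sum_{\alpha,\beta}z^\alpha u^\beta\,\xi_{\alpha\beta},\qquad\xi_{\alpha\beta}\in\textstyle\bigwedge^i\mathsf V .$$
It lies in the completion of $\Omega^i_X$ if and only if $\xi_{\alpha\beta}\in\bigwedge^i\mathsf V_\alpha$ for all $\alpha,\beta$. It lies in the completion of $F_I$ if and only if every $\xi_{\alpha\beta}$ is in the $k$-span of the $e_J$ with $J\le I$.

Both conditions are imposed coefficient by coefficient. Hence the completion of $\mathcal J_I$ is generated by the monomials $z^\alpha$ for which $\bigwedge^i\mathsf V_\alpha$ contains an element of the form
$$e_I+\sum_{J<I}c_Je_J,\qquad c_J\in k .$$
This condition depends only on the support of $\alpha$. So the completed ideal is generated by squarefree monomials, and $\mathcal J_I$ is radical.

Finally, $\mathcal J_I$ is the unit ideal at $x$ if and only if the condition holds for $\alpha=0$. The space $\mathsf V_0$ has basis $(e_m)_{m\in \Gamma}$. So this happens exactly when $I\subset \Gamma$, that is, when $x\notin W_I$. ∎

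## 4. Blowing up strata

The two lemmas of this section are standard; for the second, compare [Go]. We include proofs valid in every characteristic.

An *elementary blow-up* of an snc pair $(Z,E)$ is the blow-up $\mu:Z'\to Z$ of a stratum of codimension $2$, with boundary $E'=\mu^{-1}(E)_{\rm red}$. The pair $(Z',E')$ is snc, and
$$K_{Z'}+E'=\mu^*(K_Z+E).$$
If $(Z,E)$ lifts to $W_2(k)$, so does $(Z',E')$, by blowing up the lifted stratum.

If $E$ is the support of an effective ample $\mathbf Q$-divisor, then so is $E'$. To see this, pull the divisor back and subtract a small multiple of the exceptional divisor.

**Lemma 4.1.** *Let $\mu:Z'\to Z$ be a composite of elementary blow-ups, and let $W\subset Z$ be a union of strata. Then $W'=\mu^{-1}(W)_{\rm red}$ is a union of strata, and $R\mu_*\mathcal I_{W'}=\mathcal I_W$.*

*Proof.* We may assume that $\mu$ is a single blow-up, with center $S$. The first assertion holds because $\mu$ is monomial in local coordinates. Since $R\mu_*\mathcal O_{Z'}=\mathcal O_Z$, it suffices to show that $\mathcal O_W\to R\mu_*\mathcal O_{W'}$ is an isomorphism.

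Unions of strata are locally defined by squarefree monomials, so their scheme-theoretic intersections are reduced. For two such unions $Y_1,Y_2$, on either $Z$ or $Z'$, we thus have an exact sequence of structure sheaves of reduced schemes
$$0\to\mathcal O_{Y_1\cup Y_2}\to\mathcal O_{Y_1}\oplus\mathcal O_{Y_2}\to\mathcal O_{Y_1\cap Y_2}\to0 .$$
By induction on the number of strata contained in $W$, we may assume that $W$ is a stratum. Near a point of $W\cap S$ there are three cases.

* If $W\subset S$, then $W'$ is a $\mathbf P^1$-bundle over $W$.
* If $W\cap S$ has codimension $2$ in $W$, then $W'$ is the blow-up of $W$ along the smooth subvariety $W\cap S$.
* If $W\cap S$ has codimension $1$ in $W$, then $W'$ is a copy of $W$ together with a $\mathbf P^1$-bundle over $W\cap S$, glued along a section of the bundle.

The claim is standard in the first two cases. In the third it follows from the exact sequence above. ∎

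**Lemma 4.2.** *Let $G_1,\dots,G_l$ be effective divisors supported on $E$. After finitely many elementary blow-ups, the ideal $\sum_\nu\mathcal O(-G_\nu)$ generates an invertible ideal.*

*Proof.* It suffices to make any two of the divisors locally comparable, because this property is preserved by pullback. Write their difference as $\sum c_aE_a$. Call a component of $E_a\cap E_b$ *bad* if $c_a>0>c_b$, and give it the weight $c_a-c_b$.

Blow up a bad stratum of maximal weight. The exceptional divisor has coefficient $c_a+c_b$. A new bad stratum is its intersection with the strict transform of some $E_e$ that meets the center. There are two possibilities.

* If $c_a+c_b>0>c_e$, the new weight is less than $c_a-c_e$.
* If $c_e>0>c_a+c_b$, the new weight is less than $c_e-c_b$.

In either case it is less than the weight of a bad stratum that was already present. So the maximal weight, or the number of strata attaining it, decreases. The process ends with no bad strata, and then the two divisors are locally comparable. ∎

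## 5. Proofs of Theorems A and B

*Proof of Theorem A.* By Proposition 3.2, it suffices to show that for every $I$,
$$H^j(X,\kappa\otimes N\otimes P_I\otimes\mathcal I_{W_I})=0\qquad(j>0).\tag{1}$$

Let $\mathfrak b$ be the base ideal of the sections of $P_I^{\otimes3}$ given by Lemma 3.1. By Lemma 4.2, there is a composite of elementary blow-ups $\mu:(Z,E)\to(X,D)$ with $\mathfrak b\,\mathcal O_Z=\mathcal O_Z(-G)$. Here $G$ is an effective divisor supported on $E$, and
$$G_{\rm red}=\mu^{-1}(W_I)_{\rm red},\qquad 3\mu^*P_I-G\ \text{ is globally generated.}$$
Since $\kappa$ is ample, (M2) and Section 4 give an effective ample $\mathbf Q$-divisor $A$ on $Z$ whose support is exactly $E$.

Choose a rational number $0<\varepsilon<1/3$ such that all coefficients of $\varepsilon G$ are less than $1$. Then choose a rational number $\delta>0$ such that all coefficients of $\delta A$ are less than $\varepsilon$. Represent $N$ and $P_I$ by integral divisors, and put
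$$H=\mu^*(N+P_I)-\varepsilon G+\delta A .$$
This divisor is ample, since
$$H=\mu^*N+(1-3\varepsilon)\mu^*P_I+\varepsilon(3\mu^*P_I-G)+\delta A$$
is a sum of three nef divisors and an ample one.

The coefficients of $\delta A-\varepsilon G$ lie in $(-1,0)$ on the components of $G$, and in $(0,1)$ on the other components of $E$. Therefore
$$K_Z+\lceil H\rceil=K_Z+E-G_{\rm red}+\mu^*(N+P_I)=\mu^*(\kappa+N+P_I)-G_{\rm red}.$$
We have $\dim Z=n-3$, and in positive characteristic $(Z,E)$ lifts to $W_2(k)$. By Theorem 2.1 this line bundle has no higher cohomology. By Lemma 4.1 and the projection formula, its derived direct image on $X$ is $\kappa\otimes N\otimes P_I\otimes\mathcal I_{W_I}$. This proves (1).

For the logarithmic statement, use the weight filtration of $\Omega^i_X(\log D')$. Its quotients are direct sums of sheaves $\Omega^{i-c}_S$, where $S$ is a stratum of codimension $c$. By (M1), $S$ is a product of spaces $X_m$ with $m\le n$, and $(\kappa\otimes N)|_S$ is an external product of bundles of the form $\kappa\otimes(\text{nef})$. The result follows from the case just proved and the Künneth formula. ∎

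*Proof of Theorem B.* Let $L$ be ample. On every F-curve, $L$ has degree at least $1$ and $\kappa$ has degree $1$. So $N=L-\kappa$ is F-nef, and (3) follows from Theorem A.

For $n\le8$, every F-nef divisor is $\mathbf Q$-linearly equivalent to an effective combination of boundary divisors. This is proved in [FG] for $n\le6$, in [La] for $n=7$, and in [FM, Theorem 1.3] for $n=8$. The statement is combinatorial and independent of the field. It implies that F-nef divisors are nef: they are nonnegative on curves not contained in the boundary, and curves in the boundary are handled by induction using (M1). This proves (1).

If the class of $L$ is $S_n$-invariant, so is that of $N$. For $n\le44$, invariant F-nef divisors are nef in every characteristic [FM, Corollary 1.5]. This proves (2). ∎

## 6. Proof of Theorem C

### 6.1. Ample bundles and the F-conjecture

We have seen that the F-conjecture makes $L-\kappa$ nef for every ample $L$. Conversely, assume that $L-\kappa$ is nef for all ample $L$ on all $X_m$ with $m\le n$. Suppose that the F-conjecture fails for some such $m$, and take $m$ minimal. Then $m\ge5$.

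For a real divisor class $x$ on $X_m$, put
$$t(x)=\min\{t:x+t\kappa\text{ is nef}\}=\max\{-x\cdot c:\ c\in\overline{NE}(X_m),\ \kappa\cdot c=1\}.$$
This function is convex and positively homogeneous. It takes integer values on integral classes. Otherwise $L=x+\lceil t(x)\rceil\kappa$ would be ample with $L-\kappa$ not nef.

The F-nef classes with $t>0$ contain a nonempty open set. Choose $x$ in this set at which $t$ is differentiable. The maximum is then attained at a unique $c$, which spans an extremal ray, and $x\cdot c<0$.

Take integral classes $x_l$ with $x_l-lx$ bounded as $l\to\infty$. For every integral class $y$, differentiability and homogeneity give
$$t(x_l+y)-t(x_l)\longrightarrow-y\cdot c .$$
Hence $y\cdot c\in\mathbf Z$.

Next we show that $D_S\cdot c\ge0$ for every boundary divisor $D_S$. By minimality of $m$, the class $x$ is nef on $D_S$. Write $c$ as a limit of effective cycles, separate the components contained in $D_S$, and pass to a subsequence. This gives $c=c'+c''$ in $\overline{NE}(X_m)$ with $x\cdot c'\ge0$ and $D_S\cdot c''\ge0$. By extremality, $c'$ is a nonnegative multiple of $c$. Since $x\cdot c<0$, it is zero, and so $D_S\cdot c\ge0$.

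The numbers $D_S\cdot c$ are thus nonnegative integers, and by (M2) one of them is positive. Choose a forgetful map to $\overline M_{0,4}$ that sends that $D_S$ to a boundary point. The pullbacks of the three boundary points are linearly equivalent and have no common components. So at least three of the $D_S\cdot c$ are positive. Now (M2) gives
$$\kappa\cdot c\ge\frac{3(m-3)}{m-1}>1,$$
a contradiction. This proves (1). ∎

### 6.2. An F-nef divisor that is not nef

The notation in this subsection is independent of that in Sections 3–5. Let $q\ge10^7$ be a power of $p=\operatorname{char}k$. Let $V$ be the set of polynomials of degree at most $5$ over $\mathbf F_q$. We label the $q^6+1$ markings by $V\sqcup\{\infty\}$.

A *block* is one of the $q^2$ sets
$$B_{t,c}=\{v\in V:v(t)=c\},\qquad t,c\in\mathbf F_q .$$
Each block has $q^5$ elements. Two distinct blocks are disjoint or meet in $q^4$ elements. Consequently:

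$(*)$ *Two unions of blocks with fewer than $q^4$ common elements are disjoint.*

Note that $V$ itself is a union of blocks. For a set $\mathcal S$ of blocks, let $U(\mathcal S)$ be their union. Put
$$s=\lfloor q^2/21\rfloor,\qquad w=q^2,\qquad r=4ws .$$
Since $q^2/22\le s\le q^2/21$ and $41\cdot22^4<10^7$, we have
$$s\ge q,\qquad 41q^7\le s^4,\qquad 5r<q^4.\tag{2}$$

**Lemma 6.1.** *If $|\mathcal S|\ge s$, then $|V\setminus U(\mathcal S)|\le ws$.*

*Proof.* We may assume that $|\mathcal S|=s$. Choose $v\in V$ uniformly at random. For $t\in\mathbf F_q$, let $Y_t$ be $1$ if $B_{t,v(t)}\in\mathcal S$, and $0$ otherwise. By interpolation, any six of the $Y_t$ are independent. Their sum $Y$ has mean $\lambda=s/q\ge1$.

Expand $\mathbf E(Y-\lambda)^6$ in the variables $Y_t-\mathbf EY_t$, and group the terms by which of the six indices coincide. A term in which some index occurs only once has expectation zero. There are $41$ partitions of a six-element set with no singleton, and each has at most three parts. Since $\mathbf E|Y_t-\mathbf EY_t|^a\le\mathbf EY_t$ for $a\ge2$, each such partition contributes at most $\lambda^3$.

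Markov's inequality now gives $\Pr(Y=0)\le41/\lambda^3$. So at most $41q^9/s^3$ elements are uncovered, and this is at most $ws$ by (2). ∎

A *witness* is one of the following pairs $(a,U)$:

* the pair $(w|\mathcal S|,\,U(\mathcal S))$, for a possibly empty set $\mathcal S$ of at most $s$ blocks;
* the pair $(r,V)$.

For $I\subset V$, define
$$f(I)=\max_{(a,U)}\big(a-|U\setminus I|\big),$$
where the maximum is over all witnesses. Then $f\ge0$, $f$ vanishes on singletons, $f(V)=r$, and $f(B)\ge w$ for every block $B$. A witness that attains the maximum for $I$ satisfies $|U\setminus I|\le r$.

Moreover,
$$f(I)\ge w|\mathcal S|-|U(\mathcal S)\setminus I|\qquad\text{whenever }|\mathcal S|\le3s.\tag{3}$$
For $|\mathcal S|\le s$ this is the definition. For $|\mathcal S|>s$, Lemma 6.1 gives $r-|V\setminus I|\ge3ws-|U(\mathcal S)\setminus I|$.

The second case of the next proof is modelled on the recombination of minimal cuts in [HHM].

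**Lemma 6.2.** *Let $A_1,A_2,A_3\subset V$ be disjoint. Put $A=A_1\cup A_2\cup A_3$ and $I_i=A\setminus A_i$. Then*
$$f(A)+f(A_1)+f(A_2)+f(A_3)\ge f(I_1)+f(I_2)+f(I_3).$$

*Proof.* Choose a witness $(a_i,U_i)$ attaining $f(I_i)$ for each $i$.

*Case 1: one of them, say the third, is $(r,V)$.* Then $|A_3|\le r$ and
$$f(A)\ge f(I_3)+|A_3| .$$
Since $I_1\cap I_2=A_3$, we have $|U_1\cap U_2|\le3r$. By (2) and $(*)$, the sets $U_1$ and $U_2$ are disjoint. Using the first two witnesses for $A_2$ and $A_1$ respectively gives
$$f(A_2)\ge f(I_1)-|U_1\cap A_3|,\qquad f(A_1)\ge f(I_2)-|U_2\cap A_3| .$$
Add these three inequalities and use $f(A_3)\ge0$.

*Case 2: the witnesses come from sets of blocks $\mathcal S_1,\mathcal S_2,\mathcal S_3$.* Put
$$\mathcal T_0=\mathcal S_1\cup\mathcal S_2\cup\mathcal S_3,\quad\mathcal T_1=\mathcal S_2\cap\mathcal S_3,\quad\mathcal T_2=\mathcal S_1\cap\mathcal S_3,\quad\mathcal T_3=\mathcal S_1\cap\mathcal S_2,$$
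and let $T_i=U(\mathcal T_i)$.

We have $T_1\subset U_2\cap U_3$ and $A_1=I_2\cap I_3$, so $|T_1\setminus A_1|\le2r$. The same holds for $T_2$ and $T_3$. Any two of $T_1,T_2,T_3$ therefore share at most $4r$ elements, and so they are disjoint by (2) and $(*)$. In particular no block lies in all three $\mathcal S_i$. Hence
$$\sum_{i=0}^3|\mathcal T_i|=\sum_{i=1}^3|\mathcal S_i| .$$

Apply (3) to $(A,\mathcal T_0)$ and to each $(A_i,\mathcal T_i)$. It remains to prove
$$|T_0\setminus A|+\sum_{i=1}^3|T_i\setminus A_i|\le\sum_{i=1}^3|U_i\setminus I_i| .$$
We compare the contributions of each $v\in V$.

* Suppose that $v\in A_1$; the cases $v\in A_2$ and $v\in A_3$ are symmetric. It contributes $1$ on the left if it lies in the disjoint union $T_2\cup T_3$, and $0$ otherwise. In the former case $v\in U_1\setminus I_1$, so it contributes $1$ on the right.
* Suppose that $v\notin A$ lies in one of $T_1,T_2,T_3$. It contributes $2$ on the left. It lies in at least two of the $U_i$, so it contributes at least $2$ on the right.
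* Suppose that $v\notin A$ lies in none of $T_1,T_2,T_3$. It contributes at most $1$ on the left, and only if it lies in some $U_i$. In that case it also contributes on the right. ∎

Index the boundary divisors by the side $I\subset V$ that does not contain $\infty$. Let $\psi_\infty$ be the cotangent line class at $\infty$, and define
$$N=r\,\psi_\infty-\sum_{I\subsetneq V,\ |I|\ge2}f(I)\,D_I .$$

**The divisor $N$ is F-nef.** An F-curve $C$ determines a partition of the markings into four parts $A_1,\dots,A_4$, say with $\infty\in A_4$. The standard intersection numbers are as follows (see [KM] or [FM, §2]).

* A boundary divisor has degree $1$ on $C$ if each of its sides is a union of two parts. It has degree $-1$ if one of its sides is a single part, and degree $0$ otherwise.
* The class $\psi_\infty$ has degree $1$ on $C$ if $A_4=\{\infty\}$, and degree $0$ otherwise.

Since $f(V)=r$ and $f$ vanishes on singletons, we obtain, in the notation of Lemma 6.2,
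$$N\cdot C=f(A)+\sum_{i=1}^3f(A_i)-\sum_{i=1}^3f(I_i)\ge0 .$$

**The divisor $N$ is not nef.** The points $(v(t))_{v\in V}$ and $\infty$ are distinct points of $\mathbf P^1$ over $k(t)$. They define a morphism $\gamma:\mathbf P^1\to\overline M_{0,q^6+1}$ whose image is not contained in the boundary. Thus $\deg\gamma^*D_I\ge0$ for all $I$.

The bundle $\psi_\infty$ is the pullback of $\mathcal O(1)$ under Kapranov's morphism [Ka]. This morphism sends a configuration $((x_v)_{v\in V},\infty)$ to the point with homogeneous coordinates $(x_v-x_0)_{v\ne0}$. Along $\gamma$ these coordinates are polynomials of degree at most $5$, so $\deg\gamma^*\psi_\infty\le5$.

At $t\in\mathbf F_q$, the finite markings collide in the $q$ clusters $B_{t,c}$. In the limiting stable curve, each cluster lies on its own branch attached to the component carrying $\infty$. So $\gamma(t)\in D_{B_{t,c}}$ for all $c$, and $\deg\gamma^*D_B\ge1$ for each of the $q^2$ blocks $B$. Using $f\ge0$, $f(B)\geq w$ and (2), we conclude that
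$$\deg\gamma^*N\le5r-q^2w=5r-q^4<0 .$$
This proves Theorem C(2). ∎
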